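\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\OO}{{\mathcal{O}}}
\newcommand{\NN}{{\mathcal{N}}}
\newcommand{\FF}{{\mathcal{F}}}
\newcommand{\dd}{{\mathfrak{d}}}
\newcommand{\Gal}{{\mathrm{Gal}}}
\newcommand{\Aut}{{\mathrm{Aut}}}
\newcommand{\PGL}{{\mathrm{PGL}}}
\newcommand{\an}{{\mathrm{an}}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dlog}{dlog}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Decomposition groups: arbitrary number fields]{On the Decomposition Groups of a Galois Group with Restricted Ramification: Arbitrary Number Fields}
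\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11R32, 11S20; Secondary 11G32, 14G22}
\keywords{Restricted ramification, decomposition group, Belyi map, stable reduction}

\begin{abstract}
Let $K$ be a number field and $v$ be a place of $K$ above a sufficiently large prime $p$. We construct a Belyi map over $K$ whose reduction is inseparable at $v$ and good at all the other places above $p$. From it we obtain a finite set $S$ of places, in which $v$ is the only place above $p$, such that the absolute Galois group of $K_v$ embeds in the Galois group of the maximal extension of $K$ unramified outside $S$. The field $K$ is not assumed to be totally real or CM, and no automorphic forms are used.
\end{abstract}

\maketitle

\section{Introduction}\label{introduction}
Let $K$ be a number field, $S$ be a finite set of places of $K$ containing the infinite ones, and $K_S$ be the maximal extension of $K$ unramified outside $S$. Put $G_{K,S}=\Gal(K_S/K)$. For a finite place $v\in S$, an embedding $\overline{K}\rightarrow\overline{K}_v$ defines a homomorphism
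\begin{align}\label{eq:decomposition}
\Gal(\overline{K}_v/K_v)\rightarrow G_{K,S},
\end{align}
whose image is a decomposition group at $v$. The question whether \eqref{eq:decomposition} is injective was raised by Greenberg, among others (see \cite{Chenevier,CC}). It asks whether all the finite extensions of $K_v$ can be globalized using one finite set of ramified places.

Let $p$ be the residue characteristic of $v$ and $\ell\ne p$ be a prime. Chenevier \cite{Chenevier} proved injectivity when $K$ is a CM field, $v$ is split over the maximal totally real subfield, and $S$ contains $v$, its complex conjugate and the places above $\ell$. Chenevier and Clozel \cite{CC} proved it for $K=\Q$ and $S=\{p,\ell,\infty\}$, and indicated the extension to totally real fields. Both proofs use Galois representations attached to automorphic forms. By base change one obtains a result for any $K$, provided that $S$ contains \emph{all} the places above $p$ and $\ell$.

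These constructions take place over a totally real or CM field, so they cannot separate two places of $K$ which agree on every subfield of this kind. For example, if $K$ is a cubic field with a complex place and $p$ splits completely in $K$, they require the three places above $p$ to be in $S$. To our knowledge, no finite set $S$ omitting one of these places was known to make \eqref{eq:decomposition} injective. We show that for every $K$ and almost every $v$, all the other places above $p$ can be omitted.

\begin{thm}\label{main}
Let $K$ be a number field. There is an integer $N_K\geq1$ with the following property. For every prime $p\nmid N_K$ and every place $v$ of $K$ above $p$, there is a finite set $S$ of places of $K$ such that $v$ is the only place of $S$ above $p$, and \eqref{eq:decomposition} is injective.
\end{thm}

The proof is completed in \S~\ref{decomposition}. The theorem has two limitations. It excludes finitely many places of $K$, among them those above the primes ramified in $K$. Also, $S$ contains the bad places of a certain Belyi map, which we do not control. In particular we do not decide whether one can take for $S$ the set consisting of $v$, the infinite places and the places above a single prime $\ell$.

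The argument rests on the fact that an element $\sigma$ in the kernel of \eqref{eq:decomposition} acts trivially on the $2$-adic cohomology of every curve with good reduction outside $S$, if $S$ contains the places above $2$. Hence $\sigma$ fixes each component of positive genus in the stable reduction of such a curve at $v$. A cover which is given near a point by $z^p=\Psi(x)$ has a component of this kind above a small disc around a nondegenerate critical point of $\Psi$. This computation is due to Lepage \cite[\S~2.2]{Lepage}, who used it to prove resolution of nonsingularities (in the sense of Tamagawa \cite{Tamagawa}) for Mumford curves. It follows that $\sigma$ moves the critical points of $\Psi$ by a small amount only, and our task is to produce enough critical points.

The difficulty is that the covers must be wild at $v$ and \'etale at the other places above $p$, which rules out the Kummer covers used by Lepage. We replace them with a single Belyi map $\psi$, defined over $K$, which reduces to a map factoring through Frobenius at $v$ and has good reduction at the other places above $p$. This map is used twice. Composed with finitely many tame Belyi maps, it yields every $\mu_p$-torsor of a disc to any given order. Its iterated preimages yield a deeply ramified tower of fields inside $K_S$, over which the limited precision of a cover of degree $p$ is sufficient. The critical points which we compute are those of $F(x)G(s/x)$, as in the principle of stationary phase \cite{Laumon}.

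Several other ideas in the proof have a history. Iterated preimages as a source of extensions with restricted ramification appear in the works of Anderson and Ihara \cite{AI} and of Aitken \textit{et al.} \cite{AHM}. The coexistence of good and bad reduction in a Hurwitz space of four point covers was studied by Bouw and Wewers \cite{BW}. The passage to characteristic $p$ in \S~\ref{critical} follows Deligne \cite{Deligne}. Injectivity results of a different kind are known when $S$ is infinite (\cite[\S~9.4]{NSW}, \cite{Ivanov}), and for maximal pro-$p$ quotients when $S$ is finite (Schmidt \cite{Schmidt}).

In \S~\ref{covers} we state the properties of $\psi$, define $S$ and describe the Galois action on covers. The torsors are constructed in \S~\ref{torsors}, and their critical points are computed in \S~\ref{critical}. We deduce the theorem in \S~\ref{decomposition}. The construction of $\psi$, which is independent of the other sections, is given in \S~\ref{belyi}.

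\section{The covers and the Galois action}\label{covers}
Put $U=\PP^1\setminus\{0,1,\infty\}$. Let $O$ be a subring of a field of characteristic $0$. By a \emph{Belyi map over $O$} we mean a finite morphism $\theta:\PP^1_O\rightarrow\PP^1_O$ which is \'etale over $U_O$ and satisfies $\theta(\{0,1,\infty\})\subset\{0,1,\infty\}$. The last condition gives $\theta^{-1}(U_O)\subset U_O$, so a composition of Belyi maps over $O$ is a Belyi map over $O$. For a finite place $w$ of $K$, let $O_w\subset K$ be the valuation ring of $w$. A Belyi map over $K$ is a Belyi map over $O_w$ for almost all $w$.

The following proposition is proved in \S~\ref{belyi}.
\begin{prop}\label{prop:psi}
There is a nonzero multiple $N_K$ of $6\,\mathrm{disc}(K)$ with the following property. For every $p\nmid N_K$ and every place $v$ above $p$, there is a Belyi map $\psi$ over $K$ with $\psi(0)=0$, such that
\begin{enumerate}[leftmargin=*]
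\item\label{it:psi 1} $\psi$ is a Belyi map over $O_w$ for each place $w\ne v$ above $p$.
\item\label{it:psi 2} $\psi$ extends to a finite endomorphism of $\PP^1_{O_v}$, whose reduction is $\overline{\beta}(x^p)$ for a separable $\overline{\beta}\in\F_p(x)$.
\item\label{it:psi 3} The rational function $\psi'/p$ has a nonzero reduction at $v$.
\end{enumerate}
\end{prop}

Until \S~\ref{belyi} we fix such $p$, $v$ and $\psi$. Then $p\geq5$ and $K_v$ is unramified over $\Q_p$. Fix an embedding $\overline{K}\subset\overline{K}_v$. Let $\C_p$ be the completion of $\overline{K}_v$, $\OO$ be its ring of integers, and $\val$ be the valuation with $\val(p)=1$. Choose a primitive $p$-th root of unity $\zeta\in\OO$ and set
\begin{align*}
\varpi=\zeta-1,\qquad \delta=\val(\varpi)=\frac1{p-1}.
\end{align*}
Recall that $p/\varpi^{p-1}\equiv-1\pmod\varpi$. The different of a finite extension $L'/L$ of $p$-adic fields is denoted $\dd_{L'/L}$.

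By Proposition~\ref{prop:psi} we can choose $\alpha\in\overline{\F}_p$ such that $\overline{\beta}$ is \'etale at $\alpha^p$, $\overline{\beta}(\alpha^p)\ne0,\infty$, and $\psi'/p$ is a unit on the residue disc of $\alpha$. Let $\kappa$ be a finite field which contains the residue field of $v$, the element $\alpha$, and a $(p-1)$-th root of the quotient
\begin{align}\label{eq:quotient}
\overline{(\psi'/p)}(\alpha)\big/\overline{\beta}{}'(\alpha^p).
\end{align}
Denote $q=|\kappa|$, let $W\subset\OO$ be the ring of Witt vectors of $\kappa$, and put $W'=W[\zeta]$. Then $W'/\varpi=\kappa$, and $\OO/\varpi$ is a $\kappa$-algebra. Also choose $s_0\in K$ such that $\val(s_0)=1$, and $s_0(1-s_0)$ is a unit at the other places above $p$.

We define $S$ to be the set consisting of $v$, the infinite places, the places dividing $2(q-1)$, the finite places $w$ such that $\psi$ is not a Belyi map over $O_w$, and those where $s_0(1-s_0)$ is not a unit. This set is finite, and $v$ is its only member above $p$. Let $R$ be the ring of $S$-integers of $K_S$. Then $\psi$ is a Belyi map over $R$, $s_0\in U(R)$ and $\mu_{q-1}\subset R$. Let $\NN$ be the kernel of \eqref{eq:decomposition}, i.e., the group of elements of $\Gal(\overline{K}_v/K_v)$ which fix $K_S$. It acts on $\C_p$ by continuity and fixes $W$.

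We use Berkovich spaces over $\C_p$. A point of an analytic curve has \emph{positive genus} if its reduced residue field is the function field of a curve of positive genus over $\overline{\F}_p$. By L\"uroth's theorem, the preimages of such a point under a finite surjective morphism also have positive genus. The points of positive genus of a smooth proper curve correspond to the components of positive geometric genus in the special fiber of any semistable model (\cite[\S~4.3]{Berkovich}, \cite[\S~1]{Lepage}).

For $s\in U(R)$, put $X_s=\PP^1_R\setminus\{0,1,s,\infty\}$. The four sections are disjoint, and both $x$ and $s/x$ are morphisms $X_s\rightarrow U_R$.

\begin{lem}\label{lem:Galois action}
Let $Y\rightarrow X_s$ be a finite \'etale morphism. Each $\sigma\in\NN$ fixes the points of positive genus of $Y^{\an}_{\C_p}$, and hence their images in $(\PP^1_{\C_p})^{\an}$.
\end{lem}
\begin{proof}
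The cover descends to the ring $O$ of $S$-integers of a finite extension $K'\subset K_S$ of $K$. Let $\overline{Y}$ be the normalization of $\PP^1_O$ in it. The cover is tame along the four sections, because their generic points have characteristic $0$. By Abhyankar's lemma \cite[Exp.~XIII, \S~5]{SGA1}, $\overline{Y}$ is smooth and proper over $O$. Since $2$ is invertible in $O$, the representation of $\Gal(\overline{K}/K')$ on $V=H^1(\overline{Y}_{\overline{K}},\Q_2)$ is unramified outside $S$. Therefore $\sigma$ acts trivially on $V$.

Let $Z$ be the geometric special fiber of the stable model of $\overline{Y}_{\overline{K}_v}$, marked by the points outside $Y$. Then $\sigma$ acts on $Z$, and there are $\sigma$-equivariant maps
\begin{align*}
V\hookleftarrow H^1(Z,\Q_2)\twoheadrightarrow\bigoplus_iH^1(Z_i,\Q_2),
\end{align*}
where the $Z_i$ are the normalizations of the irreducible components of $Z$. The element $\sigma$ permutes the summands on the right hand side as it permutes the components, and it acts trivially on their sum. Thus it preserves every $Z_i$ of positive genus.
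\end{proof}

\section{The $\mu_p$-torsors of the unit disc}\label{torsors}
Let $D=\{x:\val(x)>0\}$ be the open unit disc over $\C_p$. Define $\FF$ to be the set of $F\in W'[[x]]^{\times}$ with the following property: there is a Belyi map $\theta$ over $R$ such that the cover $\theta^{-1}(D)\rightarrow D$ has an open and closed part isomorphic to the cover $z^p=F(x)$ of $D$. We write $\overline{F}\in\kappa[[x]]^{\times}$ for the reduction of $F$. Put
\begin{align*}
\theta_*(x)=1-x^{q-1}.
\end{align*}
This is a Belyi map over $R$, and it maps the residue disc of each element of $\kappa^{\times}$ isomorphically onto $D$, over $W$.

\begin{lem}\label{lem:one torsor}
There is $F\in\FF$ with $\overline{F}{}'(0)\ne0$.
\end{lem}
\begin{proof}
Let $X$ and $t$ be coordinates, defined over $W$, on the residue discs of $\alpha$ and $\overline{\beta}(\alpha^p)$, obtained by translation. On the first disc $\psi$ is given by $t=P(X)\in W[[X]]$, where
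\begin{align*}
\overline{P}(X)=u(X^p),\qquad u\in X\kappa[[X]],\quad u'(0)\ne0,\qquad P'=pH,\quad H\in W[[X]]^{\times}.
\end{align*}
Thus $W'[[X]]$ is free of rank $p$ over $W'[[t]]$, and the extension is \'etale after inverting $p$.

Expand $P(X+\varpi T)-P(X)$ in powers of $\varpi T$. The coefficients of $(\varpi T)^j$ for $1\leq j<p$ are divisible by $p$, the first of them is $pH$, and the coefficient for $j=p$ reduces to $u'(X^p)$. Hence
\begin{align*}
\varpi^{-p}\left(P(X+\varpi T)-P(X)\right)\equiv u'(X^p)T^p-\overline{H}(X)T\pmod\varpi.
\end{align*}
The quotient $\overline{H}(0)/u'(0)$ equals \eqref{eq:quotient}, so it is a $(p-1)$-th power in $\kappa^{\times}$. The right hand side therefore has $p$ simple roots in $\kappa[[X]]$, and these lift to roots $T\in W'[[X]]$ of the left hand side by Hensel's lemma. Each root defines an automorphism $X\mapsto X+\varpi T(X)$ of $W'[[X]]$ over $W'[[t]]$. We conclude that $W'[[X]][1/p]$ is a cyclic \'etale extension of degree $p$ of the principal ideal domain $W'[[t]][1/p]$.

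Let $\tau(X)=X+\varpi T(X)$ be a generator of the Galois group. By Kummer theory the extension is generated by a unit $z$ with $\tau(z)=\zeta z$. Multiplying $z$ by a power of $\varpi$ we can assume $z\in W'[[X]]^{\times}$, and then $z^p=F_0(t)$ with $F_0\in W'[[t]]^{\times}$. Reducing the identity $z(X+\varpi T)=(1+\varpi)z(X)$ modulo $\varpi^2$ gives $\overline{T}\overline{z}'=\overline{z}$, so $\overline{z}'(0)\ne0$. Since $\overline{F}_0(u(X^p))=\overline{z}(X)^p$, we obtain $\overline{F}_0'(0)\ne0$.

Now take $\theta=\theta_*\circ\psi$, and let $F$ be the series $F_0$ written in the coordinate $x=\theta_*$ of the residue disc of $\overline{\beta}(\alpha^p)$.
\end{proof}

We have an action of certain changes of coordinate on $\FF$. For distinct $\xi_1,\xi_2$ in $\{0,\infty\}\cup\mu_{q-1}$, both different from $1$, let $A$ be the M\"obius transformation taking $(0,1,\infty)$ to $(1,\xi_1,\xi_2)$. It is an automorphism of $\PP^1$ over $R$ and over $W$. Let $\Theta$ be the finite set consisting of the maps $\theta_*\circ A$ and of the map $2x-x^2$. Each $\eta\in\Theta$ is a Belyi map over $R$, fixes $0$, and restricts to an automorphism of $D$ defined over $W$. If $\theta$ is a Belyi map giving $F\in\FF$, then $\eta\circ\theta$ shows that
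\begin{align}\label{eq:stability}
F\circ\eta^{-1}\in\FF,\qquad \eta\in\Theta,
\end{align}
where $\eta^{-1}$ is the inverse power series.

The second half of the next proof is the usual argument for the finite generation of the Nottingham group (see \cite{Camina}).
\begin{lem}\label{lem:Nottingham}
The reductions of the series $\eta^{-1}$, $\eta\in\Theta$, generate a dense submonoid of the group $\Aut(\kappa[[x]])$ of invertible substitutions.
\end{lem}
\begin{proof}
The group is profinite, so the closure $\Gamma$ of this monoid is a subgroup. The reductions of the maps $A$ are all the elements of $\PGL_2(\kappa)$ taking $0$ to $1$, and $\theta_*$ is invertible as a germ at $1$. Taking quotients of two germs $\theta_*\circ A$, we see that $\Gamma$ contains all the M\"obius germs $cx/(1-c'x)$, $c\in\kappa^{\times}$, $c'\in\kappa$.

For $j\geq1$ let $\Gamma_j$ be the additive group of those $c\in\kappa$ such that $\Gamma$ contains a series congruent to $x+cx^{j+1}$ modulo $x^{j+2}$. It suffices to prove $\Gamma_j=\kappa$ for all $j$. This is clear for $j=1$. Substituting $x/(1-x/2)$ in $x-x^2/2$ gives $x-x^3/4+\ldots$, so $\Gamma_2\ne0$. Conjugation by $x\mapsto cx$ shows that $\Gamma_2$ is stable under multiplication by squares, hence $\Gamma_2=\kappa$. The commutator of $x+cx^{i+1}+\ldots$ and $x+c'x^{i'+1}+\ldots$ has the form
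\begin{align*}
x\pm(i-i')cc'x^{i+i'+1}+\ldots.
\end{align*}
For $j\geq3$ at least one of $j-2$ and $j-4$ is prime to $p$. We use $(i,i')=(1,j-1)$ or $(2,j-2)$ accordingly, and conclude by induction.
\end{proof}

\begin{cor}\label{cor:all torsors}
For any $G\in1+x\kappa[[x]]$ and $J\geq1$, there are $F_1,F_2\in\FF$ and $c\in\kappa^{\times}$ such that $\overline{F}_1\overline{F}_2\equiv cG\pmod{x^J}$.
\end{cor}
\begin{proof}
Write $G=G_1G_2$ with $G_i\in1+x\kappa[[x]]$ and $G_i'(0)\ne0$, which is possible because $q>2$. If $F$ is as in Lemma~\ref{lem:one torsor}, then $\overline{F}/\overline{F}(0)-1$ and $G_i-1$ are uniformizers of $\kappa[[x]]$, so they differ by an invertible substitution. Now apply \eqref{eq:stability} and Lemma~\ref{lem:Nottingham}.
\end{proof}

\section{The computation of the critical points}\label{critical}
Let $F,G\in1+x\kappa[[x]]$. If $x$ and $z$ are topologically nilpotent elements of a complete $\kappa$-algebra, we define $b_j(x,z)$ by the expansion
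\begin{align}\label{eq:expansion}
\frac{F(x(1+y))\,G(z(1+y)^{-1})}{F(x)G(z)}=1+b_1(x,z)y+b_2(x,z)y^2+\ldots.
\end{align}
We will use this in $\kappa[[X]]$ and in $\OO/\varpi$. A nonzero element of $\OO/\varpi$ has a well-defined valuation, which is smaller than $\delta$.

\begin{lem}\label{lem:critical point}
Let $s\in U(R)$ and $x_0\in\C_p$ satisfy $0<\val(x_0)<\val(s)$, and put $z_0=s/x_0$. Assume that for some $F$ and $G$ we have, in $\OO/\varpi$,
\begin{align*}
b_1(x_0,z_0)=0,\qquad \val(b_2(x_0,z_0))=\varepsilon<\delta/2.
\end{align*}
Then $\val(\sigma x_0-x_0)>\delta/2$ for all $\sigma\in\NN$.
\end{lem}
\begin{proof}
Choose $J$ such that $x_0^J$ and $z_0^J$ are divisible by $\varpi$. By Corollary~\ref{cor:all torsors} there are $F_1,\ldots,F_4\in\FF$ such that $\overline{F}_1\overline{F}_2$ and $\overline{F}_3\overline{F}_4$ are congruent to constant multiples of $F$ and $G$ modulo $x^J$. Let $\theta_1,\ldots,\theta_4$ be the corresponding Belyi maps. Pull back $\theta_1,\theta_2$ along $x:X_s\rightarrow U_R$ and $\theta_3,\theta_4$ along $s/x:X_s\rightarrow U_R$, and let $Y\rightarrow X_s$ be the fiber product of these four finite \'etale covers. Over the annulus $0<\val(x)<\val(s)$, the cover $Y^{\an}_{\C_p}$ has an open and closed part given by extracting $p$-th roots of the four factors of
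\begin{align*}
\Psi(x)=F_1(x)F_2(x)F_3(s/x)F_4(s/x).
\end{align*}
This part has a finite surjective morphism to the cover $z^p=\Psi(x)$. By Lemma~\ref{lem:Galois action}, $\sigma$ fixes the image in $(\PP^1_{\C_p})^{\an}$ of every point of positive genus of the latter cover.

Write
\begin{align*}
\Psi_0(y)=\Psi(x_0(1+y))/\Psi(x_0)=1+a_1y+a_2y^2+\ldots\in\OO[[y]].
\end{align*}
Modulo $\varpi$ this is \eqref{eq:expansion} at $(x_0,z_0)$, whence $\val(a_1)\geq\delta>2\varepsilon$ and $\val(a_2)=\varepsilon$. By Hensel's lemma $\Psi_0'$ has a zero $y_1$ with $\val(y_1)\geq\delta-\varepsilon>\varepsilon$. Then
\begin{align*}
\Psi_0(y_1+y)/\Psi_0(y_1)=1+a_2'y^2+a_3'y^3+\ldots\in\OO[[y]],\qquad \val(a_2')=\varepsilon.
\end{align*}
Choose $\rho\in\OO$ with $a_2'\rho^2=\varpi^p$, so that $\val(\rho)=(p\delta-\varepsilon)/2$. Put $x_1=x_0(1+y_1)$ and consider the closed disc $x=x_1+x_0\rho T$, $\val(T)\geq0$. Since $3\val(\rho)>p\delta$, on this disc
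\begin{align*}
\Psi(x)=\Psi(x_1)\left(1+\varpi^p(T^2+E(T))\right),
\end{align*}
where $E$ has Gauss norm smaller than $1$. Substitute $z=\Psi(x_1)^{1/p}(1+\varpi Z)$. The equation $z^p=\Psi(x)$ becomes an integral equation in $T$ and $Z$, with reduction
\begin{align*}
Z^p-Z=T^2.
\end{align*}
This is a smooth connected curve of genus $(p-1)/2$. Therefore $\sigma$ fixes the Gauss point of the disc, which means $\val(\sigma x_1-x_1)\geq\val(x_0\rho)>\delta/2$. Because $\val(x_1-x_0)\geq\delta-\varepsilon>\delta/2$ and $\sigma$ is an isometry, the lemma follows.
\end{proof}

Next we show that a uniformizer of a given totally ramified extension is a critical point of the required kind. We do this first in characteristic $p$.

\begin{lem}\label{lem:char p}
Let $P\in\kappa[[X]]$ have order $d\geq2$, where $d\not\equiv1\pmod p$, and assume that $P'$ is nonzero, of order $m$. There are $F,G\in1+x\kappa[[x]]$ and $x,z\in X\kappa[[X]]$ such that $xz=P$, $x$ has order $1$, $b_1(x,z)=0$, and $b_2(x,z)$ has order at most $m+d-1$.
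\end{lem}
\begin{proof}
The series $XP'/P$ has order $m+1-d\geq0$. For $r=1,2$ the integer
\begin{align*}
j=r(d-1)+m+1-d
\end{align*}
equals $m$ and $m+d-1$, respectively. Both values are positive and their difference is prime to $p$. Fix $r$ such that $p\nmid j$. For $c\in\kappa^{\times}$ put
\begin{align*}
\Phi=1+cX^j,\qquad h=\dlog\Phi/\dlog P.
\end{align*}
Then $h$ has order $r(d-1)$, and we choose $c$ such that its leading coefficient is $r$. The series $h/(r-h)$ has leading coefficient $1$, so it equals $z^r$ for some $z\in\kappa[[X]]$ of order $d-1$. Set $x=P/z$, a uniformizer of $\kappa[[X]]$. Define $G$ and $F$ by
\begin{align*}
G(T)=1+T^r,\qquad F(x)=\Phi/G(z).
\end{align*}

Let $A(T)=TF'(T)/F(T)$ and $B(T)=TG'(T)/G(T)$. Applying $(1+y)\frac{d}{dy}$ logarithmically to the left hand side of \eqref{eq:expansion} gives
\begin{align}\label{eq:log derivative}
A(x(1+y))-B(z(1+y)^{-1})=\left(A(x)-B(z)\right)+\left(xA'(x)+zB'(z)\right)y+\ldots.
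\end{align}
By the choice of $z$ we have $B(z)=rz^r/(1+z^r)=h$, and then
\begin{align*}
A(x)\dlog x=\dlog\Phi-B(z)\dlog z=h(\dlog P-\dlog z)=h\dlog x.
\end{align*}
Thus $A(x)=B(z)$, and \eqref{eq:log derivative} shows $b_1=0$ and $2b_2=xA'(x)+zB'(z)$. Differentiating the identity $A(x)=B(z)$ yields $xA'(x)\dlog x=zB'(z)\dlog z$, so that
\begin{align*}
2b_2=zB'(z)\frac{\dlog P}{\dlog x}=\frac{r^2z^r}{(1+z^r)^2}\cdot\frac{\dlog P}{\dlog x}.
\end{align*}
This series has order $r(d-1)+m+1-d=j\leq m+d-1$.
\end{proof}

\begin{cor}\label{cor:small different}
Let $s\in U(R)$ be such that $L=W[1/p](s)$ is totally ramified over $W[1/p]$, with uniformizer $s$. Let $L'\subset\overline{K}_v$ be a totally ramified extension of $L$ of degree $d\not\equiv1\pmod p$. If $\val(s)<\delta/4$ and $\val(\dd_{L'/L})<\delta/4$, then $\NN$ fixes $L'$ pointwise.
\end{cor}
\begin{proof}
Let $\pi$ be a uniformizer of $L'$, and write $s=\widetilde{P}(\pi)$ with $\widetilde{P}\in X^dW[[X]]^{\times}$. The Weierstrass polynomial of $\widetilde{P}(X)-s$ is the minimal polynomial of $\pi$ over $L$, hence $\widetilde{P}'(\pi)$ generates $\dd_{L'/L}$. Let $P$ be the reduction of $\widetilde{P}$. Since $\val(\dd_{L'/L})<1$, the series $P'$ is nonzero, and its order $m$ satisfies $m\val(\pi)=\val(\dd_{L'/L})$.

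Take $F,G,x,z$ as in Lemma~\ref{lem:char p}, and consider the homomorphism $\kappa[[X]]\rightarrow\OO_{L'}/p$ taking $X$ to $\pi$. Let $x_0,z_1\in\OO_{L'}$ lift the images of $x$ and $z$. Then $x_0$ is a uniformizer of $L'$ and $x_0z_1\equiv s\pmod p$. The element $z_0=s/x_0$ satisfies $\val(z_0-z_1)\geq1-\val(x_0)>\delta$. Thus $(x_0,z_0)$ is the image of $(x,z)$ in $\OO/\varpi$. It follows that $b_1(x_0,z_0)=0$ and
\begin{align*}
\val(b_2(x_0,z_0))\leq(m+d-1)\val(\pi)<\val(\dd_{L'/L})+\val(s)<\delta/2.
\end{align*}
By Lemma~\ref{lem:critical point}, $\val(\sigma x_0-x_0)>\delta/2$ for $\sigma\in\NN$.

The element $\sigma$ fixes $L$, so $\sigma x_0$ is a conjugate of $x_0$ over $L$. The different $\dd_{L'/L}$ is generated by the product of the differences between $x_0$ and its other conjugates, and these differences are integral. If $\sigma x_0\ne x_0$ we obtain $\val(\sigma x_0-x_0)\leq\val(\dd_{L'/L})<\delta/4$, a contradiction. Hence $\sigma$ fixes $L'=L(x_0)$.
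\end{proof}

\section{The decomposition group}\label{decomposition}
To apply Corollary~\ref{cor:small different} to every extension, we use the iterated preimages of $s_0$ under $\psi$. Put $L_0=W[1/p]$, and note that $s_0$ is a uniformizer of $L_0$.

\begin{lem}\label{lem:tower}
There are $s_n\in U(R)$, $n\geq1$, such that $L_n=L_0(s_n)$ is a totally ramified extension of $L_{n-1}$ with uniformizer $s_n$, and
\begin{align*}
\val(s_n)\leq p^{-n},\qquad \val(\dd_{L_n/L_0})\geq n.
\end{align*}
\end{lem}
\begin{proof}
By Proposition~\ref{prop:psi}, the expansion of $\psi$ at $0$ belongs to $xW[[x]]$ and its reduction is a nonzero series in $x^p$. Let $e\geq p$ be the order of this reduction. Given $s_{n-1}$, the Weierstrass polynomial of $\psi(x)-s_{n-1}$ is an Eisenstein polynomial of degree $e$ over $L_{n-1}$. Let $s_n$ be one of its roots. Then $L_{n-1}(s_n)=L_0(s_n)$, because $s_{n-1}=\psi(s_n)$. This field is totally ramified of degree $e$ over $L_{n-1}$, with uniformizer $s_n$. Its different is generated by $\psi'(s_n)$, which is divisible by $p$.

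The fiber of $\psi$ over $s_{n-1}\in U(R)$ is a closed subscheme of $\psi^{-1}(U_R)\subset U_R$, finite and \'etale over $R$. By the definition of $K_S$ it is a disjoint union of sections. Hence $s_n\in U(R)$.
\end{proof}

Let $L_{\infty}$ be the union of the fields $L_n$. We need the following result of Coates and Greenberg \cite[\S~2]{CG} on deeply ramified extensions. If $L_0\subset L_1\subset\ldots$ are finite extensions of $\Q_p$ and $\val(\dd_{L_n/L_0})\rightarrow\infty$, then
\begin{align}\label{eq:deeply ramified}
\lim_{n\rightarrow\infty}\val(\dd_{L_n(y)/L_n})=0\qquad\text{for every }y\in\overline{\Q}_p.
\end{align}

\begin{proof}[Proof of Theorem~\ref{main}]
We show that $\NN$ is trivial. Let $n$ be large enough so that $\val(s_n)<\delta/4$. For $d\not\equiv0,1\pmod p$, each root of $x^d-s_n$ generates a totally ramified extension of $L_n$ of degree $d$, whose different has valuation smaller than $\val(s_n)$. By Corollary~\ref{cor:small different}, $\NN$ fixes all these roots. Every positive integer prime to $p$ divides such a $d$, namely itself or its double. Therefore $\NN$ fixes the maximal tamely ramified extension of $L_n$, and in particular the maximal unramified extension $L_0^{\mathrm{ur}}$.

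Since $L_{\infty}/L_0$ is totally ramified, there is an element of $\Gal(\overline{K}_v/L_{\infty})$ which lifts the Frobenius of $L_0^{\mathrm{ur}}/L_0$. The closed subgroup which it generates is procyclic and maps onto $\widehat{\Z}$, so it meets the inertia group trivially. Its fixed field $M$ is thus totally ramified over $L_0$, and $ML_0^{\mathrm{ur}}=\overline{K}_v$. It remains to show that $\NN$ fixes each $y\in M$.

By Lemma~\ref{lem:tower} and \eqref{eq:deeply ramified}, we can choose $n$ such that $\val(s_n)$ and $\val(\dd_{L_n(y)/L_n})$ are both smaller than $\delta/4$. The extension $L_n(y)/L_n$ is totally ramified. If its degree is prime to $p$, it is tame and we have seen that $\NN$ fixes it. If its degree is divisible by $p$, then $\NN$ fixes it by Corollary~\ref{cor:small different}.
\end{proof}

\begin{cor}\label{cor:completions}
Let $v$ and $S$ be as in Theorem~\ref{main}. Every finite extension of $K_v$ is the completion, at a place above $v$, of a finite extension of $K$ unramified outside $S$.
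\end{cor}
\begin{proof}
Identify $\Gal(\overline{K}_v/K_v)$ with a closed subgroup $\Delta$ of $G_{K,S}$, and let $\Delta'<\Delta$ be open. Choose an open normal subgroup $V$ of $G_{K,S}$ with $V\cap\Delta<\Delta'$. Then $\Delta'V\cap\Delta=\Delta'$, so the fixed field of $\Delta'V$ has the required completion.
\end{proof}

\section{The Belyi map $\psi$}\label{belyi}
It remains to prove Proposition~\ref{prop:psi}. We take $\psi=\beta\circ\varphi$, where $\varphi\in K(x)$ has degree $p$ and four branch points $0,1,\lambda,\infty$, and $\beta$ is a Belyi map over $\Z_{(p)}$ which sends $\lambda$ to $\{0,1,\infty\}$. All the asymmetry between the places above $p$ comes from $\varphi$.

We begin with $\beta$. Its construction is Belyi's \cite{Belyi1,Belyi2}, performed for a generic $\lambda$ in order to keep track of the reduction. Let $n=[K:\Q]$ and fix a $\Z$-basis $e_1,\ldots,e_n$ of $\OO_K$. For $\mathcal{D}\in\Z[t_1,\ldots,t_n]$ and $\lambda=\sum_it_ie_i\in K$, write $\mathcal{D}(\lambda)=\mathcal{D}(t_1,\ldots,t_n)$.

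\begin{lem}\label{lem:Belyi}
There is a nonzero $\mathcal{D}\in\Z[t_1,\ldots,t_n]$ with the following property. If $p$ is a prime, $\lambda\in\OO_K\otimes\Z_{(p)}$ and $\mathcal{D}(\lambda)\in\Z_{(p)}^{\times}$, then there is a Belyi map $\beta$ over $\Z_{(p)}$ with $\beta(0)=0$ and $\beta(\lambda)\in\{0,1,\infty\}$.
\end{lem}
\begin{proof}
Let $k=\Q(t_1,\ldots,t_n)$ and $\chi\in\Z[t_1,\ldots,t_n][x]$ be the characteristic polynomial of $\sum_it_ie_i$. Let $\Sigma\subset\PP^1(\overline{k})$ consist of $0,1,\infty$ and the roots of $\chi$. The first step of Belyi's algorithm, which repeatedly applies the minimal polynomial of a point of maximal degree, is valid over any field of characteristic $0$. It produces a nonconstant $h\in k(x)$ such that $h(\Sigma)$ and the branch points of $h$ lie in a finite set $\{r_1,\ldots,r_m\}\subset\PP^1(k)$. After composing $h$ with a M\"obius transformation, we can assume that the $r_i$ are distinct elements of $k$, and we can assume $m\geq2$.

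Choose $\mathcal{D}\ne0$ such that the following hold over $\Lambda=\Z[t_1,\ldots,t_n,\mathcal{D}^{-1}]$. The $r_i$ belong to $\Lambda$ and their differences are units. The map $h$ is a finite endomorphism of $\PP^1_{\Lambda}$, \'etale over the complement of the sections $r_i$. It sends the sections $0,1,\infty$ and the subscheme $\chi=0$ into the union of these sections. All these properties are preserved by the specialization $\Lambda\rightarrow\Z_{(p)}$ defined by $\lambda$, and we keep the notation $h,r_i$ after specializing.

Choose an integer $c$ prime to $p$ such that the numbers $c_i=c/\prod_{j\ne i}(r_i-r_j)$ are integers, and put $g=\prod_i(x-r_i)^{c_i}$. By partial fractions,
\begin{align*}
\sum_ic_i=0,\qquad \frac{g'}{g}=\frac{c}{\prod_i(x-r_i)}.
\end{align*}
The numerator and denominator of $g$ are monic, of the same degree, and coprime modulo $p$. Hence $g$ is a finite endomorphism of $\PP^1_{\Z_{(p)}}$, with $g(r_i)\in\{0,\infty\}$ and $g(\infty)=1$. The formula for $g'/g$ shows that $g$ is \'etale away from the sections $r_i$ and $\infty$. Therefore $g\circ h$ is a Belyi map over $\Z_{(p)}$ sending $\lambda$ to $\{0,1,\infty\}$. We obtain $\beta$ by composing it with a suitable automorphism of $U$.
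\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:psi}]
Put $e=\prod_{f=1}^n(2^f-1)$. The $e$-th powers of the elements of $\OO_K$ are Zariski dense in the affine space with coordinates $t_1,\ldots,t_n$. Choose such a power $\lambda_0\ne0,\pm1$ with $\mathcal{D}(\lambda_0)\ne0$, and define
\begin{align*}
N_K=\left|6\,\mathrm{disc}(K)\,\mathcal{D}(\lambda_0)\,\mathrm{N}_{K/\Q}(\lambda_0^3-\lambda_0)\right|.
\end{align*}
Let $p\nmid N_K$ and $v$ be a place above $p$. For a place $w$ above $p$, denote the residue field by $\kappa_w$. If $|\kappa_w|=p^f$, then $\gcd(p-2,p^f-1)$ divides $2^f-1$. Hence $\lambda_0$ is a $(p-2)$-th power in $\kappa_w^{\times}$, and we can choose $\xi_w\in\kappa_w$ such that
\begin{align*}
\xi_w^{p-2}=\lambda_0\quad\text{in }\kappa_w\quad(w\ne v),\qquad\qquad \xi_v^p=\lambda_0\quad\text{in }\kappa_v.
\end{align*}
In all cases $\xi_w\ne0,\pm1$, by the choice of $N_K$. Since $p$ is unramified in $K$, by weak approximation there is $b\in K$ such that
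\begin{align*}
b\equiv\frac{\xi_w+1}{2\xi_w}\pmod w\quad(w\mid p,\ w\ne v),\qquad\qquad \frac bp\equiv-\frac1{\xi_v+1}\pmod v.
\end{align*}
Define
\begin{align*}
a=\frac{p-(p-1)b}{(p-1)-(p-2)b},\qquad \xi=\frac ab,\qquad c=\frac{1-b}{1-a},\qquad \varphi(x)=c\,\frac{x^{p-1}(x-a)}{1-bx}.
\end{align*}
The congruences below show that these expressions are defined. The map $\varphi$ fixes $0,1$ and $\infty$. Its derivative is
\begin{align*}
\varphi'(x)=\frac{c\,x^{p-2}Q(x)}{(1-bx)^2},\qquad Q(x)=-(p-1)bx^2+(p+(p-2)ab)x-(p-1)a.
\end{align*}
The definition of $a$ is equivalent to $Q(1)=0$. The product of the roots of $Q$ is $\xi$, hence
\begin{align}\label{eq:derivative}
\varphi'(x)=-(p-1)bc\,\frac{x^{p-2}(x-1)(x-\xi)}{(1-bx)^2}.
\end{align}
Put $\lambda=\varphi(\xi)=c^2\xi^p$.

Let $w\ne v$ be a place above $p$. Modulo $w$ we have $2b-1\equiv\xi_w^{-1}$, and then
\begin{align*}
a\equiv\frac{\xi_w+1}2,\qquad \xi\equiv\xi_w,\qquad c\equiv-\xi_w^{-1},\qquad 1-ab\equiv-\frac{(\xi_w-1)^2}{4\xi_w},\qquad \lambda\equiv\xi_w^{p-2}=\lambda_0.
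\end{align*}
Thus $a$, $b$, $c$ and $1-ab$ are units at $w$, and $\varphi$ is a finite endomorphism of $\PP^1_{O_w}$ of degree $p$. By \eqref{eq:derivative} it is \'etale away from the sections $0,1,\xi,\infty$. It is therefore \'etale over the complement of the sections $0,1,\lambda,\infty$.

At $v$, both $a$ and $b$ are divisible by $p$, and
\begin{align*}
\frac ap\equiv-1-\frac bp,\qquad \xi\equiv\xi_v,\qquad c\equiv1,\qquad \lambda\equiv\xi_v^p=\lambda_0.
\end{align*}
Thus $\varphi$ is a finite endomorphism of $\PP^1_{O_v}$ with reduction $x^p$. By \eqref{eq:derivative}, the reduction of $\varphi'/p$ is a nonzero multiple of $x^{p-2}(x-1)(x-\xi_v)$. Over $K$ the branch points of $\varphi$ lie in $\{0,1,\lambda,\infty\}$, again by \eqref{eq:derivative}.

We have shown that $\lambda\equiv\lambda_0$ at every place above $p$. As $p$ is unramified, $\lambda\in\lambda_0+p(\OO_K\otimes\Z_{(p)})$, and consequently $\mathcal{D}(\lambda)\in\Z_{(p)}^{\times}$. Let $\beta$ be given by Lemma~\ref{lem:Belyi} and put $\psi=\beta\circ\varphi$. The scheme $\beta^{-1}(U)$ is disjoint from the sections $0,1,\lambda,\infty$. Hence $\psi$ is a Belyi map over $K$, and over $O_w$ for each $w\ne v$ above $p$, and $\psi(0)=0$. The reduction $\overline{\beta}$ is separable, because it is \'etale over $U_{\F_p}$, and the reduction of $\psi$ at $v$ is $\overline{\beta}(x^p)$. Finally $\psi'/p=\beta'(\varphi)\cdot\varphi'/p$, and both factors have a nonzero reduction at $v$.
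\end{proof}

\end{document}
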